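\documentclass[12pt]{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amsfonts,amsmath,amssymb}
\allowdisplaybreaks
\def\rmd{\mathrm d}
\def\rme{\mathrm e}
\def\rmi{\mathrm i}
\def\Rc{\check R}
\def\re{\mathop{\mathrm{Re}}}
\def\im{\mathop{\mathrm{Im}}}

\begin{document}

\title{A Baxter-type equation and logarithmic conductivity of the Lorentz mirror model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lorentz mirror model on the square lattice is studied at mirror density $8/9$. The probability $T_N$ that a ray crosses a strip of width $N$ is expressed, for every $N$, through the solution of a scalar equation of Baxter type. It is proved that $N T_N \sim (2\pi)^{-1} \log N$. Hence Fick's law fails, and the conductivity diverges at the rate, and with the coefficient, predicted by the supersymmetric sigma model. It also follows that the mean square of the maximal displacement of a ray in the plane is superdiffusive.
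\end{abstract}

\section{Introduction}

The Lorentz mirror model \cite{RuiCoh} describes a ray of light moving along the edges of $\mathbb Z^2$. Each vertex independently carries the two-sided mirror $/$ with probability $p/2$, carries the mirror $\backslash$ with probability $p/2$, and is empty with probability $1-p$. The ray is reflected by the mirrors and goes straight through the empty vertices. The mirrors are placed once and for all, so the motion has infinite memory.

Let a ray enter the strip $\{1, \ldots, N\} \times \mathbb Z$ from the left, and denote by $T_N$ the probability that it leaves on the right. If the strip separates two reservoirs of particles, the mean current per row is proportional to $T_N$, see \cite{ChiLef}. Thus $N T_N$ is the conductivity at scale $N$. Fick's law states that it has a finite positive limit, as it does for a random walk.

For $0 < p < 1$ this law is believed to fail. Simulations show a diffusion coefficient growing like the logarithm of time \cite{CohWan}. Jacobsen, Read and Saleur \cite{JacReaSal} argued that such loop models are described by the Goldstone phase of a supersymmetric sigma model. From this description Nahum, Serna, Somoza and Ortu\~no \cite{NahSerSomOrt} obtained, and tested numerically, the growth law $(2\pi)^{-1} \log N$ for the number of trajectories spanning a system of size $N$. More recent simulations of transmission are reported in \cite{GuHao}.

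Little has been proved. Kozma and Sidoravicius \cite{KozSid} showed that a ray reaches distance $N$ with probability at least $1/(2N+1)$. There are transport results in high dimensions \cite{ElbGloHer} and for a hierarchical model \cite{LefTas}. To our knowledge, it has not been decided for any $0<p<1$ whether $N T_N$ is bounded.

We solve this problem for $p = 8/9$ using an idea of Razumov and Stroganov \cite{RazStr}. They expressed sums of components of a ground state of the XXZ chain through the elementary symmetric polynomials in its Bethe roots. These polynomials can be found because, at the point they considered, the Baxter equation is a linear relation between shifts of one function, whose solution is singled out by a zero of high order \cite{Str}. At $p=8/9$ the mirror model is the integrable Brauer loop model \cite{MarNieRie}, and $T_N$ is a sum of products of ground state components. We show that this sum has a description of the same kind.

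Namely, there is a unique function
\[
Q(y) = \prod_{j=1}^N (1 - y_j^2/y^2) = 1 + r_1 y^{-2} + \ldots + r_N y^{-2N}
\]
such that
\begin{equation}
H(v) := (2v+3) \, Q(v+1) + (2v-3) \, Q(v-1) = O(v^{2N+1}), \qquad v \to 0. \label{e:bax}
\end{equation}
We prove that for $p = 8/9$ and every $N$
\begin{equation}
T_N = (-1)^N \left[ 2 Q(3/2) - Q(1/2) \right], \label{e:exact}
\end{equation}
and we deduce our main result,
\begin{equation}
\lim_{N \to \infty} \frac{N T_N}{\log N} = \frac{1}{2\pi}. \label{e:main}
\end{equation}

The ground states of the Brauer model were studied on a cylinder in \cite{deGNie,DiFZin,KnuZin}, and on a strip by Ponsaing and Zinn-Justin \cite{PonZin}. We use one result of the latter paper, stated in Section 3. The closest predecessor of our calculation is the work of de Gier, Nienhuis and Ponsaing \cite{deGNiePon} on the current across a strip for $p=1$. From these papers we take the method of interpolation in column parameters.

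In Section 2 we check (\ref{e:exact}) for narrow strips. In Section 3 we describe the states of a half-strip, and in Section 4 we prove (\ref{e:exact}). Relation (\ref{e:main}) is proved in Section 5 and applied to a ray in the plane in Section 6.

\section{Results for narrow strips}

From now on $p = 8/9$. For $N=1$ the ray either goes straight through or turns into the column, which it then leaves to either side with equal probability. Hence $T_1 = 1/9 + 4/9 = 5/9$.

For $N = 2$ cut the strip horizontally and send a ray into one of the halves along one of the two columns. Adding a row to this half must not change the law of the outcome. It follows that the ray returns along the other column with probability $1/5$, leaves through the nearer side with probability $3/5$, and leaves through the farther side with probability $1/5$. Now insert a row between two independent halves. A ray entering this row is transmitted with probability $161/225$ if its first vertex is empty, and with probability $77/225$ otherwise. Therefore
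\[
T_2 = \frac19 \cdot \frac{161}{225} + \frac89 \cdot \frac{77}{225} = \frac{259}{675}.
\]

The solutions of (\ref{e:bax}) for $N = 1$ and $N=2$ are
\[
Q(y) = 1 + \frac{1}{2y^2}, \qquad Q(y) = 1 + \frac{4}{5y^2} - \frac{3}{25 y^4}.
\]
Substituting them into (\ref{e:exact}), we find $5/9$ and $259/675$ again.

\section{States of a half-strip}

Put $d(x) = (1+x)(2-x)$ and
\[
a(x) = \frac{2(1-x)}{d(x)}, \qquad b(x) = \frac{2x}{d(x)}, \qquad c(x) = \frac{x(1-x)}{d(x)},
\]
so that $a+b+c=1$. Attach a parameter $z_j \in (-1/2, 1/2]$ to the $j$th column. Give the states $/$, $\backslash$ and ``empty'' in this column the probabilities $a$, $b$ and $c$ taken at $x = 1/2 - z_j$. We write $T_N(z)$ for the transmission probability. The original model corresponds to $z = 0$.

No ray can pass vertically through $N$ consecutive rows filled with the mirrors $/$. Almost surely such blocks occur above and below any row, so every ray entering the strip leaves it.

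The part of the strip below a horizontal cut has $N$ legs pointing up. Some of them are joined in pairs, and the others lead to the sides. We call a partial pairing of $\{1, \ldots, N\}$ a \emph{pattern}, and a pattern with one distinguished unpaired point a \emph{marked pattern}. Let $V_N$ and $V'_N$ be the vector spaces with these two bases.

Denote by $\psi \in V_N$ the law of the pattern of the half-strip. Define $\varphi \in V_N'$ as follows: its component $(\pi, i)$ is the probability that the pattern is $\pi$ and that leg $i$ leads to the right side. The vector $\bar\varphi$ is defined in the same way with the left side. Reflection in a horizontal line interchanges the two mirrors, so the upper half-strip is described by $\psi^* = \psi(-z)$, $\varphi^* = \varphi(-z)$ and $\bar\varphi^* = \bar\varphi(-z)$.

We calculate with patterns by representing them as tensors in $(\mathbb C^{m+1})^{\otimes N}$. A pair is represented by $\sum_{\lambda=0}^m |\lambda\rangle \otimes |\lambda\rangle$, the marked point by $|1\rangle$, and any other unpaired point by $|0\rangle$. For large $m$ these tensors are linearly independent. All our operators, and the bilinear form $\langle \cdot | \cdot \rangle$, are built from Kronecker symbols. Their matrix elements in the bases of patterns are therefore polynomials in $m$, a closed loop giving the factor $m+1$. \emph{These polynomials are always evaluated at $m=0$.}

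A vertex whose west, east, south and north edges carry the indices $w,e,s,n$ has the weight
\[
a \, \delta_{wn} \delta_{se} + b \, \delta_{ws} \delta_{ne} + c \, \delta_{we} \delta_{sn}.
\]
Let $M^{\lambda\mu}$ be the operator of a row with the index $\lambda$ at the left end and $\mu$ at the right end. Adding a row to the half-strip, we obtain
\begin{equation}
\psi = M^{00} \psi, \qquad \varphi = M^{00} \varphi + M^{01} \psi, \qquad \bar\varphi = M^{00} \bar\varphi + M^{10} \psi. \label{e:stat}
\end{equation}
The operator $M^{00}$ is a convex combination of maps which send patterns to patterns, and marked patterns to marked patterns or to zero. One of them is given by the row of mirrors $/$. Its $N$th power sends every pattern to the pattern without pairs, and every marked pattern to zero. Hence (\ref{e:stat}), with the components of $\psi$ summing to $1$, determines the three vectors. They are rational in $z$ and continuous on $(-1/2,1/2]^N$.

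A ray entering a row from the left leaves the strip at the right end of this row or through a side of one of the two half-strips. Therefore
\begin{align}
T_N(z) &= \langle \psi^* | M^{11} | \psi \rangle + \langle \psi^* | M^{10} | \varphi \rangle + \langle \varphi^* | M^{10} | \psi \rangle \label{e:T3} \\
&= 1 - \langle \psi^* | M^{10} | \bar\varphi \rangle - \langle \bar\varphi^* | M^{10} | \psi \rangle. \label{e:T2}
\end{align}
These equalities extend $T_N(z)$ to a rational function.

Denote by $E_j^{\lambda\mu}$ the matrix units acting on the $j$th factor. Let $f_i$ interchange the factors $i$ and $i+1$, and let $e_i = \sum_{\lambda,\mu} E_i^{\lambda\mu} E_{i+1}^{\lambda\mu}$. Define
\[
\Rc_i(x) = a(x) + b(x) e_i + c(x) f_i, \qquad K_j(x) = \kappa + (1 - \kappa) E_j^{00}, \qquad \kappa = \frac{1-2x}{1+2x}.
\]
The operators $\Rc_i$ satisfy the Yang--Baxter equation \cite{MarNieRie,KnuZin}
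\[
\Rc_i(x) \Rc_{i+1}(x+y) \Rc_i(y) = \Rc_{i+1}(y) \Rc_i(x+y) \Rc_{i+1}(x).
\]
It gives the first of the relations
\begin{equation}
\begin{aligned}
\Rc_i(z_i - z_{i+1}) M^{\lambda\mu}(z) &= M^{\lambda\mu}(\ldots, z_{i+1}, z_i, \ldots) \Rc_i(z_i - z_{i+1}), \\
K_1(-z_1) M^{0\mu}(z) &= M^{0\mu}(-z_1, \ldots) K_1(-z_1), \\
K_N(z_N) M^{\lambda 0}(z) &= M^{\lambda 0}(\ldots, -z_N) K_N(z_N).
\end{aligned} \label{e:int}
\end{equation}
The third relation involves only the last vertex, where it reduces to $\kappa = b/a$. The second is its mirror image.

Consider the following equations for a vector function $\Psi(z)$:
\begin{align}
\Rc_i(z_i - z_{i+1}) \Psi(z) &= \Psi(\ldots, z_{i+1}, z_i, \ldots), \qquad 1 \le i < N, \tag{B} \\
K_1(-z_1) \Psi(z) &= \Psi(-z_1, z_2, \ldots, z_N), \tag{L} \\
K_N(z_N) \Psi(z) &= \Psi(z_1, \ldots, z_{N-1}, -z_N). \tag{R}
\end{align}
The operators $\Rc_i$ and $K_j$ preserve the sum of components in $V_N$. So (\ref{e:int}) and the uniqueness in (\ref{e:stat}) show that $\psi$ satisfies all three equations, that $\varphi$ satisfies (B) and (L), and that $\bar\varphi$ satisfies (B) and (R).

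Conversely, \emph{a rational solution of all three equations is a scalar function times $\psi$ if it takes values in $V_N$, and is zero if it takes values in $V'_N$.} Indeed, it is fixed by
\[
K_1(z_1) \Rc_1(z_1 + z_2) \cdots \Rc_{N-1}(z_1 + z_N) K_N(z_1) \Rc_{N-1}(z_1 - z_N) \cdots \Rc_1(z_1 - z_2).
\]
Take $z_1$ near $1/4$ and the other $z_j$ near $0$. This operator is then a convex combination of maps of the kind considered above, in which $E_1^{00} f_1 \cdots f_{N-1}$ has a positive coefficient. The $N$th power of this map destroys all pairs and annihilates all marked patterns, which proves the statement. We call it the uniqueness property.

Now we state the result of Ponsaing and Zinn-Justin \cite{PonZin} that we need. It is the case of identified boundaries and loop weight $1$ in their paper. Put $w_j = z_j^2$ and
\begin{gather*}
\Delta(w,w') = (w-w')^2 - 2(w+w') + 1, \qquad k(w,w') = \frac{(w-w')(5/2 - w - w')}{\Delta(w,w')}, \\
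Z_N = \mathrm{Pf} \left[ k(w_i,w_j) \right] \prod_{i<j} \frac{\Delta(w_i,w_j)}{w_i - w_j}.
\end{gather*}
For odd $N$ the matrix is bordered skew-symmetrically by a column of ones. \emph{Equations} (B), (L), (R) \emph{have a solution in $V_N$ whose components are polynomials in $z$ of total degree at most $N(N-1)$ with sum $Z_N$.} By the uniqueness property this solution is $Z_N \psi$. For $N=2$, for instance, its components are $d(z_1-z_2)$ and $2(1/2-z_1)(1/2+z_2)$, and $Z_2 = 5/2 - w_1 - w_2$.

A pattern does not record to which side a leg leads. Nevertheless, $\varphi$ can be recovered from $\psi$. For this we use an operator modelled on the generators of a twisted Yangian, see \cite{DelMacSho}. Put
\[
J_j^{\lambda\mu} = E_j^{\lambda\mu} - E_j^{\mu\lambda}, \quad J_j = J_j^{10}, \quad S_j = E_j^{10} + E_j^{01}, \quad G_{ij} = \sum_{\lambda=1}^m J_i^{1\lambda} J_j^{\lambda 0},
\]
and define three operators from $V_N$ to $V'_N$,
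\[
J = \sum_j J_j, \quad Y = \sum_j \left( \tfrac12 S_j - z_j J_j \right) - 2 \sum_{i<j} G_{ij}, \quad \bar Y = \sum_j \left( \tfrac12 S_j + z_j J_j \right) - 2 \sum_{i>j} G_{ij}.
\]
The operator $J$ marks each unpaired point in turn, so $J \psi = \varphi + \bar\varphi$. We have $G_{jj} = (m-1) E_j^{10}$. Since $\sum_j J_j^{1\lambda}$ annihilates $V_N$ for $\lambda \ge 1$, commuting it to the right gives $\sum_{i,j} G_{ij} = (m-1) J$ on $V_N$. At $m=0$ these two equalities yield $Y + \bar Y = J$.

The vector $Y\psi$ satisfies (L). Indeed, $K_1$ commutes with $J_1^{1\lambda}$ for $\lambda \ge 1$. The only other term of $Y$ acting on the first factor is $(1/2 - z_1) E_1^{10} + (1/2 + z_1) E_1^{01}$, and conjugation by $K_1(-z_1)$ interchanges its two coefficients.

To check (B), write $e = e_i$, $f = f_i$, $D = J_i - J_{i+1}$ and $x = z_i - z_{i+1}$. The sums $J_i^{\lambda\mu} + J_{i+1}^{\lambda\mu}$ commute with $e$ and $f$. Multiplication of matrix units gives $G_{i,i+1} - G_{i+1,i} = \frac12 [D, f - e]$. Using also $G_{jj} = -E_j^{10}$, we find
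\[
Y = - \tfrac12 \left( x D + [D, f-e] \right) + Y',
\]
where $Y'$ commutes with $e$ and $f$ and is symmetric in $z_i$, $z_{i+1}$. The relations $fD = -Df$, $eDe = 0$, $f^2=1$ and $ef = fe = e^2 = e$ imply
\[
\Rc_i(x) \left( xD + [D, f-e] \right) = \left( -xD + [D, f-e] \right) \Rc_i(x).
\]
In fact, both sides multiplied by $d(x)$ equal $(1-x)(2-x)[(2+x) Df + eD - De]$. Hence $Y \psi$ satisfies (B).

By left--right symmetry $\bar Y \psi$ satisfies (B) and (R). Thus the vector $\varphi - Y\psi = \bar Y \psi - \bar\varphi$ satisfies all three equations, and the uniqueness property gives
\begin{equation}
\varphi = Y \psi. \label{e:Y}
\end{equation}

\section{Relation to a Baxter-type equation}

We first establish four properties of $T_N(z)$, with the convention $T_0 = 1$.

(i) \emph{The function $Z_N^2 \prod_j (9/4 - w_j) \, T_N$ is a symmetric polynomial in $w_1, \ldots, w_N$ of degree at most $N^2$.} We have $d(1/2 - z_j) = 9/4 - w_j$. So by (\ref{e:T3}) and (\ref{e:Y}) the function is a polynomial in $z$ of degree at most $2N^2+1$. The operators $\Rc_i$ and $K_N$ are symmetric, and (\ref{e:int}) allows us to carry them from the lower vector to the upper one in (\ref{e:T2}). By (B) and (R), $T_N$ is symmetric in $z$ and even in $z_N$. Hence it is even in each $z_j$, and the degree bound in $w$ follows.

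(ii) \emph{As $z_N \to 1/2$, one has $T_N \to T_{N-1}$.} In the limit the last column contains only the mirrors $/$. It sends every ray arriving from the left out through the right side.

(iii) \emph{For $z_N = z_{N-1} + 1$ one has $T_N = T_{N-2}$.} The residue of the Pfaffian on this hyperplane is a non-zero multiple of the Pfaffian for $N-2$. By induction $Z_N$ does not vanish identically there, so $\psi$ and $\varphi$ are regular at a generic point.

The last two vertices of a row now have the parameters $x$ and $x-1$. Denote their weights by $a,b,c$ and $a',b',c'$, and join their lower legs. The two pairings of the four outer legs in which the upper legs are not joined to each other have the weights
\[
1 - (b+c)(a'+c') = 0, \qquad bc' + ca' = 0.
\]
So the third pairing has weight $1$. Thus $M^{\lambda\mu} \iota = \iota M^{\lambda\mu}$, where $\iota$ appends the pair $(N-1,N)$ to a pattern on $N-2$ points.

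Since $\Rc_{N-1}(1) = e_{N-1} = \iota \, \iota^t$, equation (B) shows that $\psi$ and $\varphi$ lie in the image of $\iota$. Their preimages satisfy (\ref{e:stat}), so they are the vectors $\psi$ and $\varphi$ for $N-2$ columns. Apply the same statement to $e_{N-1}\psi^* = \psi(\ldots,-z_N,-z_{N-1})$ and to $e_{N-1}\varphi^*$. It shows that $\iota^t \psi^*$ and $\iota^t \varphi^*$ are the upper vectors for $N-2$ columns. Now (\ref{e:T3}) gives the claim.

(iv) \emph{As $z_N \to \infty$, one has $T_N \to -3 T_{N-1}$.} In this argument we write $s = z_N$, and vectors and operators without a subscript refer to $N-1$ columns. Decompose
\[
\psi_N = u \otimes |0\rangle + \sum_{\lambda \ge 1} \chi^\lambda \otimes |\lambda\rangle.
\]
Here $u \in V_{N-1}$ has sum of components $1$, and $\chi^\lambda$ is obtained from $\chi = \chi^1 \in V'_{N-1}$ by giving the mark the index $\lambda$. We claim that
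\begin{equation}
u = \psi + O(s^{-2}), \qquad \chi = - 2 \varphi / s + O(s^{-2}). \label{e:exp}
\end{equation}

For $N=1$ this is trivial, with $\psi=1$ and $\varphi=0$. For $N \ge 2$ both $u$ and $\chi$ satisfy (B) and (L) for $N-1$ columns. Moreover, the vector
\[
f_{N-1} \Rc_{N-1}(z_{N-1} - s) \psi_N = \left[ 1 + 2 (e_{N-1} - f_{N-1})/s + O(s^{-2}) \right] \psi_N
\]
satisfies (R) at the point $N-1$. Hence the uniqueness property applies to the leading coefficient of the Laurent expansion of $(u,\chi)$ at $s=\infty$. This coefficient is therefore a multiple of $(\psi,0)$, and the normalization gives $(u,\chi) \to (\psi,0)$. Equation (R) for $\psi_N$ shows that $u$ is even in $s$. This proves the first part of (\ref{e:exp}).

Let $\chi_1$ be the coefficient of $1/s$ in $\chi$. The terms of order $1/s$ with last index $1$ show that $\chi_1 + 2 J_{N-1} \psi$ satisfies (R). The vectors $J_j\psi$ with $j<N-1$ satisfy (R) too. Hence $\chi_1 + 2\varphi = \chi_1 + 2J\psi - 2\bar\varphi$ satisfies all three equations and vanishes. This proves (\ref{e:exp}).

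Applying (\ref{e:Y}), we obtain
\[
\varphi_N = (1/2 - s) \, \psi \otimes |1\rangle - \varphi \otimes |0\rangle + O(1/s).
\]
The upper vectors have the same expansions with $-s$ in place of $s$. Up to $O(s^{-2})$, the weights of the last vertex are $a = -2/s$, $b = 2/s$ and $c = 1$. Denote the three terms of (\ref{e:T3}) for $N-1$ columns by $A_1$, $A_2$, $A_3$. Then the three terms for $N$ columns tend to
\[
A_1, \qquad -2A_1 - A_2 - 2A_3, \qquad -2A_1 - 2A_2 - A_3.
\]
Their sum is $-3T_{N-1}$, as claimed.

Properties (i)--(iv) determine the sequence $T_N(z)$. Indeed, suppose that two such sequences agree for fewer than $N$ columns. By (i)--(iii) and a count of degrees, their difference for $N$ columns is a constant times
\[
Z_N^{-2} \prod_{i<j} \Delta(w_i,w_j) \prod_j \frac{1/4 - w_j}{9/4 - w_j}.
\]
The degree of $Z_N$ in $w_N$ is at most $N-1$, so this function does not tend to zero as $w_N \to \infty$. By (iv) the constant vanishes.

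Now we construct a sequence with these properties. Take
\[
Q(y) = 1 + \sum_{j=1}^N \frac{\gamma_j}{y^2 - w_j}
\]
and define $H$ as in (\ref{e:bax}). Then $H(v) = 4 v \, g_N(v^2)$, where
\[
g_N(w) = 1 + \sum_{j=1}^N \gamma_j L(w,w_j), \qquad L(w,w') = \frac{w - w' - 2}{\Delta(w,w')}.
\]
Fix the $\gamma_j$ by the equations $g_N(w_i) = 0$, $i = 1, \ldots, N$, and put
\[
t_N = (-1)^N g_N(1/4) = (-1)^N [2Q(3/2) - Q(1/2)].
\]

One checks that $2(w - 1/4) L(w,w') = 1 - k(w,w')$. For either parity of $N$, the determinant $\det[1 - k(w_i,w_j)]$ is the square of the Pfaffian in $Z_N$. So the equations are generically nonsingular, and Cramer's rule gives
\[
Z_N^2 \, t_N = \prod_j (1/2 - 2w_j) \prod_{i<j} \frac{\Delta(w_i,w_j)^2}{(w_i - w_j)^2} \,
\det \begin{pmatrix} 1 & L(1/4, w_j) \\ 1 & L(w_i,w_j) \end{pmatrix}.
\]
The last determinant has order $N+1$ and degree at most $-N$. It has double zeros at $w_i = w_j$. Its poles are at most double at $\Delta(w_i,w_j)=0$ and at most simple at $w_j = 1/4$ and $w_j = 9/4$. This proves (i) for $t_N$.

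The other properties follow by passing to the limit in the linear equations. In each case the rescaled limiting system is block triangular and generically nonsingular.

For (ii) put $\gamma_N = (1/4 - w_N) \gamma$. The last equation becomes $g_{N-1}(1/4) - \gamma/2 = 0$. Hence $g_N(1/4) \to g_{N-1}(1/4) - \gamma = - g_{N-1}(1/4)$.

For (iii) note that both $L(w_{N-1},w_N)$ and $L(w_N,w_{N-1})$ have a pole. So $\gamma_{N-1}$ and $\gamma_N$ are of order $\Delta(w_{N-1},w_N)$, and $g_N \to g_{N-2}$.

For (iv) put $\gamma_N = w_N \gamma$. The last equation becomes $1 + \gamma/2 = 0$. Hence $g_N \to (1 - \gamma) g_{N-1} = 3 g_{N-1}$.

Thus $T_N(z) = t_N$. It remains to let $z \to 0$. Write $Q$ as a monic polynomial in $y^2$ divided by $\prod_j (y^2 - w_j)$, and replace the equations $g_N(w_i)=0$ by their divided differences. The resulting linear system for the coefficients of this polynomial is continuous at $z=0$, where it becomes (\ref{e:bax}).

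To see that (\ref{e:bax}) is nonsingular, put
\[
C(t) = \sum_{j=1}^N \frac{r_j t^{2j-1}}{(2j-1)!}, \qquad P = 2C' + C, \qquad U(y) = (2y+1) Q(y),
\]
and write $\langle A \rangle = \int_0^\infty A(t) \rme^{-t} \rmd t$. For $\re y > 0$ and $|\re v| < 1$ we have
\begin{gather}
Q(y) = 1 + \int_0^\infty C(t) \rme^{-yt} \rmd t, \qquad U(y) = 2y + 1 + \int_0^\infty P(t) \rme^{-yt} \rmd t, \label{e:lap} \\
H(v) = U(1+v) - U(1-v) = 4v - 2 \langle P \sinh vt \rangle. \label{e:H}
\end{gather}
So (\ref{e:bax}) means that
\begin{equation}
\langle A P \rangle = 2 A'(0) \quad \text{for all odd polynomials $A$ of degree less than $2N$}. \label{e:weak}
\end{equation}
Since $\langle C P \rangle = 2 \langle C^2 \rangle$, the homogeneous system has only the zero solution. This completes the proof of (\ref{e:exact}).

\section{Wide strips}

In this section $z=0$, $N$ is large, and
\[
\tau = \pi^{-1} \log N.
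\]
All implied constants are independent of $N$. We introduce the number $\alpha = U(5/2)/2$ and prove two relations, $2NT_N = |\alpha| + o(\tau)$ and $\alpha \sim \tau$. The first comes from computing one integral in two ways. The second comes from the limit of $Q$ on the scale $\tau$.

We begin with a priori bounds. Substitute $A = C$, $A = tC'$ and $A = t(tC')'$ into (\ref{e:weak}). In each case $A'(0)=r_1$, and integration by parts gives
\begin{equation}
\langle C^2 \rangle = r_1, \qquad 4 \langle t C'^2 \rangle + \langle t C^2 \rangle = 5 r_1, \qquad \langle (t^2 - 3t) C^2 \rangle = 3 r_1. \label{e:vir}
\end{equation}

We need an inequality of a type known from \cite{FreGirRah}. The Meixner--Pollaczek polynomials $p_j$, orthonormal on $\mathbb R$ with the weight $1/(\pi \cosh t)$, have the generating function
\[
\sum_{j \ge 0} p_j(t) s^j = (1+s^2)^{-1/2} \exp(2 \pi^{-1} t \arctan s).
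\]
In the unit disc $|\re \arctan s| \le \pi/4$. So Parseval's identity on the circle $|s| = 1 - 1/N$ gives $\sum_{j \le 2N} p_j(t)^2 = O(\tau \rme^{|t|})$. Since $C'$ is even, it follows that $C'(t)^2 \le c_0 \tau \rme^t \langle C'^2 \rangle$ for $t \ge 0$, with an absolute constant $c_0$.

The interval $[0, 1/(2c_0\tau)]$ therefore contributes at most half of $\langle C'^2 \rangle$. Hence $\langle C'^2 \rangle \le 4 c_0 \tau \langle t C'^2 \rangle \le 5c_0\tau r_1$. Taking $t=0$, we get $r_1^2 = O(\tau^2 r_1)$. Together with (\ref{e:vir}) this gives
\begin{equation}
r_1 = O(\tau^2), \qquad \langle (1+t^2) C^2 \rangle = O(\tau^2), \qquad \langle P^2 \rangle = O(\tau^3). \label{e:apr}
\end{equation}

By (\ref{e:lap}) and the Cauchy--Schwarz inequality, $U(2+\rmi y) = O(\tau^{3/2} + |y|)$ for real $y$, and $Q(y) = O(\tau)$ for $|\re y| \ge 1/2$. The function $\tan^{2N}(\pi y/2) \, Q(y)$ is holomorphic and bounded in the strip $|\re y| \le 1/2$. On the boundary of this strip the tangent has modulus $1$, and inside it has modulus at least $\tanh(\pi |\im y|/2)$. Since $\tanh(\pi\tau/2) = (N-1)/(N+1)$, the maximum principle yields
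\begin{equation}
Q(y) = O(\tau) \qquad \text{for } |\im y| \ge \tau. \label{e:Qb}
\end{equation}

Next we describe $H$ on the line $\re v = 1/2$. Define
\[
B(v) = \frac{\sin(\pi v/2)}{\Gamma(3/4 + v/2) \Gamma(3/4 - v/2)}, \qquad \Phi(v) = \cot^{2N}(\pi v/2) \, \frac{H(v)}{B(v)}.
\]
By (\ref{e:bax}) the function $\Phi$ is holomorphic for $|\re v| \le 1$. It is even, real on the real axis, and decays exponentially as $|\im v| \to \infty$. So it is a holomorphic function of $\cos \pi v$ in the plane cut along $(-\infty,-1]$. Cauchy's formula gives
\begin{equation}
\Phi(v) = \int_0^\infty \frac{\omega(y) \, \rmd y}{\cosh \pi y + \cos \pi v}, \qquad |\omega(y)| = \sinh \pi y \, |\im \Phi(1 + \rmi y)|. \label{e:st}
\end{equation}

The function $B$ satisfies $(3-2v) B(2-v) = (2v-1) B(v)$. This makes $U(1-v)/B(v)$ real on the line $\re v = 1$. Therefore only the term $U(1+v)$ of $H(v)$ contributes to $\omega$. We have $|B(1+\rmi y)| \asymp \rme^{\pi y} (1+y)^{-1/2}$ and $\tanh(\pi y/2) \le \exp(-2\rme^{-\pi y})$, so
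\begin{equation}
\omega(y) = O \left( (1+y)^{1/2} (\tau^{3/2} + y) \exp(-4 \rme^{\pi(\tau - y)}) \right). \label{e:om}
\end{equation}

Put $\phi(\xi) = \Phi(1/2 + \rmi \xi)$. For real $\xi$ the denominator in (\ref{e:st}) is $\cosh \pi y - \rmi \sinh \pi \xi$. Its modulus is at least $\max(\cosh \pi y, \cosh \pi \xi)$. Integrating (\ref{e:om}), we obtain
\begin{equation}
\begin{gathered}
|\phi(\xi)| + |\phi'(\xi)| = O(\tau^2/N), \qquad \phi(\xi) - \phi(0) = O(\tau^2 \rme^{\pi|\xi|}/N^2), \\
|\phi(\xi)| + |\phi'(\xi)| = O \left( \tau^2 (1+\delta) \rme^{-\pi|\xi|} \right) \quad \text{for } |\xi| = \tau + \delta, \ 0 \le \delta \le \tau.
\end{gathered} \label{e:phi}
\end{equation}

Consider the function
\begin{equation}
X(\xi) = \frac{H(1/2 + \rmi \xi)}{2 - 2\rmi\xi} = \frac{2 + \rmi\xi}{1 - \rmi\xi} \, Q(3/2 + \rmi\xi) - Q(1/2 - \rmi\xi). \label{e:X}
\end{equation}
By (\ref{e:exact}), $|X(0)| = T_N$. We can write $X = \sigma^{2N} \phi \beta$, where $\sigma = \tan(\pi/4 + \rmi\pi\xi/2)$ and $\beta = B(1/2+\rmi\xi)/(2-2\rmi\xi)$. For real $\xi$,
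\[
|\sigma| = 1, \qquad |\sigma'| = \frac{\pi}{\cosh \pi\xi}, \qquad \left| \frac{\beta(\xi)}{\beta(0)} \right|^2 = \frac{\cosh \pi\xi \, \sinh \pi\xi}{\pi \xi (1+\xi^2)}, \qquad \beta' = O(|\beta|).
\]
In particular,
\begin{equation}
X(\xi) = O(\tau^2 \rme^{\pi(|\xi| - \tau)}). \label{e:small}
\end{equation}

The integral to be computed in two ways is $\int |X'|^2 \rmd\xi$. For $|\xi| \le \tau$ the bounds (\ref{e:phi}) give
\[
X' = 2N \sigma' \sigma^{2N-1} \phi(0) \beta + O \left( \tau^2 \rme^{\pi(|\xi|-\tau)} (1+|\xi|)^{-3/2} \right).
\]
The square of the error has integral $O(\tau)$ over this interval.

Now let $|\xi| = \tau + \delta$. If $0 \le \delta \le \tau^{1/4}$, then (\ref{e:phi}) gives $X' = O(\tau^{1/2}(1+\delta))$. If $\delta \ge \tau^{1/4}$, then (\ref{e:Qb}) and Cauchy's estimate on a disc of radius $\delta/2$ give $X' = O(\tau/\delta)$. So the region $|\xi| \ge \tau$ contributes $O(\tau^{7/4})$.

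Summing residues, we find
\[
\int_{-\infty}^\infty \frac{\tanh \pi\xi}{\xi(1+\xi^2)} \, \rmd\xi = \sum_{l = 1/2, \, 3/2, \ldots} \frac{2}{l(1-l^2)} = 4.
\]
Hence the triangle inequality in $L^2$ gives
\begin{equation}
\left( \frac{1}{2\pi} \int_{-\infty}^\infty |X'|^2 \rmd\xi \right)^{1/2} = (\sqrt 8 + o(1)) \, N T_N + o(\tau). \label{e:first}
\end{equation}

For the second computation we use the Fourier transform. It follows from (\ref{e:lap}) that $-X(\xi) - 2 = \int_{\mathbb R} F(t) \rme^{\rmi\xi t} \rmd t$, where for $t>0$
\[
F(t) = C(t) \rme^{-t/2} - \alpha \rme^{-t}, \qquad F(-t) = -\frac12 \int_t^\infty P(s) \rme^{t - 5s/2} \rmd s.
\]
By (\ref{e:small}), $X$ is bounded for $|\xi| \le \tau/2$. For $|\xi| \ge \tau/2$ we use (\ref{e:H}), which gives
\[
(1 - \rmi\xi)(X+2) = 3 - \langle P \sinh((1/2 + \rmi\xi)t) \rangle.
\]
The last term has $L^2$ norm $O(\tau^{3/2})$ by (\ref{e:apr}) and Plancherel's theorem. Consequently
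\begin{equation}
\int_{-\infty}^\infty F^2 \rmd t = O(\tau). \label{e:F}
\end{equation}

Substitute $C \rme^{-t/2} = F + \alpha \rme^{-t}$ into (\ref{e:vir}). The first identity shows that $\alpha = O(\tau)$ and $r_1 = \alpha^2/2 + O(\tau^{3/2})$. By (\ref{e:apr}) we then have $\int_0^\infty t^2 F^2 \rmd t = O(\tau^2)$, and with (\ref{e:F}) this gives $\int_0^\infty t F^2 \rmd t = O(\tau^{3/2})$. The third identity now reads
\[
\int_0^\infty t^2 F^2 \rmd t - \alpha^2/2 = 3 r_1 + O(\tau^{3/2}).
\]

On the negative half-line $F(-t) = O(\tau^{3/2} \rme^{-t})$. Splitting at $t = 2\log\tau$ and using (\ref{e:F}), we see that this half-line contributes $O(\tau \log^2 \tau)$ to the integral of $t^2F^2$. Therefore
\[
\frac{1}{2\pi} \int_{-\infty}^\infty |X'|^2 \rmd\xi = \int_{-\infty}^\infty t^2 F^2 \rmd t = 2\alpha^2 + O(\tau^{3/2}).
\]
Comparison with (\ref{e:first}) gives
\begin{equation}
2 N T_N = |\alpha| + o(\tau). \label{e:Ta}
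\end{equation}

It remains to find $\alpha$. By (\ref{e:F}) the functions
\[
h_N(\zeta) = \int_0^\infty F(t) \rme^{-\tau\zeta t} \rmd t = Q(1/2 + \tau\zeta) - 1 - \frac{\alpha}{1 + \tau\zeta}
\]
are bounded in the Hardy space $H^2$ of the half-plane $\re \zeta > 0$. Take any subsequence along which $h_N$ converges weakly to some $h$ and $\alpha/\tau$ converges to some $\alpha_0$. Put
\[
q(\zeta) = 1 + \alpha_0/\zeta + h(\zeta).
\]
The functions $h_N(\zeta + 1/\tau)$ have the same weak limit $h$. So both $Q(1/2 + \rmi\tau\eta)$ and $Q(3/2 + \rmi\tau\eta)$ converge to $q(\rmi\eta)$, weakly in $L^2$ on compact sets of real $\eta \ne 0$. Note also that $q(-\rmi\eta) = \overline{q(\rmi\eta)}$.

For $0<|\eta| < 1$ we have $X(\tau\eta) \to 0$ by (\ref{e:small}). Then (\ref{e:X}) gives $\re q(\rmi\eta) = 0$ almost everywhere on this set.

On compact sets of $|\eta| > 1$, the evenness of $Q$, the bound (\ref{e:Qb}) and Cauchy's estimate for $Q''$ give
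\[
Q(1/2 - \rmi\tau\eta) = Q(-1/2 + \rmi\tau\eta) = Q(1/2 + \rmi\tau\eta) - Q'(1/2 + \rmi\tau\eta) + O(1/\tau).
\]
The term with $Q'$ is $1/\tau$ times the $\eta$-derivative of a function bounded in $L^2$, so it tends to zero as a distribution. Hence $\im q(\rmi\eta) = 0$ for almost all $|\eta| > 1$.

Thus $\zeta q(\zeta) \sqrt{1+\zeta^2}$ has real boundary values on the whole imaginary axis, attained locally in $L^2$. It is also real for positive $\zeta$. By reflection it extends to an even entire function. Since $h(\zeta) = O((\re\zeta)^{-1/2})$, averaging over unit discs shows that this function is $O(1+|\zeta|^2)$. It is asymptotic to $\zeta^2$ on the positive axis, so it equals $\zeta^2 + \mathrm{const}$.

The function $\zeta q(\zeta)$ is square integrable on the imaginary axis near $\pm\rmi$, which forces the constant to be $1$. We obtain $\zeta q(\zeta) = \sqrt{1+\zeta^2}$, and letting $\zeta \to +0$ gives $\alpha_0 = 1$. The subsequence was arbitrary, so $\alpha \sim \tau$. Now (\ref{e:Ta}) becomes
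\[
N T_N \sim \frac{\tau}{2} = \frac{\log N}{2\pi},
\]
which is (\ref{e:main}).

\section{Displacement of a ray in the plane}

Let a ray leave the origin of $\mathbb Z^2$ in a uniformly random direction. Denote by $R_t$ its maximal distance from the origin during the first $t$ steps. We show that for some constants $c_1, c_2 > 0$ and all $n \ge 2$
\begin{equation}
\sum_{t=1}^n \frac{\mathbb E R_t^2}{t^2} \ge c_1 \log^2 n, \qquad \mathbb E R_n^2 \le c_2 \, n \log^2 n. \label{e:disp}
\end{equation}
The first inequality implies $\limsup \mathbb E R_t^2 / (t \log t) > 0$.

One step of the ray acts bijectively on the pairs formed by its direction and the mirrors seen from its position, and it preserves their law. So the two-sided sequence of steps is stationary. Its law is also invariant under reversal of the ray.

Call a \emph{passage} a piece of the ray which starts in a column $j$, ends in the column $j+N+1$, and lies strictly between them at all intermediate times. A passage starts at a given time with probability $T_N/4$.

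If the ray reaches the column $2N+1$ within $t$ steps, then its last previous visits to the columns $0, \ldots, N$ all start passages. The probability of this event is therefore at most $t T_N/(4N)$. By (\ref{e:main}) and symmetry, $\mathbb P(R_t \ge r) = O(t r^{-2} \log r)$ for $r \ge 2$. Multiplying by $r$ and summing over $r \le t$ gives the second inequality in (\ref{e:disp}).

For the first inequality, keep only the passages for which $j$ lies in an independent uniformly chosen residue class modulo $N+1$. They form a stationary family and share no steps. Let $\nu_l$ be the probability that such a passage of duration $l$ starts at a given time. Then
\[
\nu := \sum_l \nu_l = \frac{T_N}{4(N+1)}, \qquad \sum_l l \nu_l \le 1.
\]
For large $N$ we have $2/\nu \le N^2$, and hence $\sum_{l \le N^2} \nu_l \ge \nu/2$.

If the first step of the ray belongs to a passage, one end of this passage is at distance at least $N/2$ from the origin. So $2 \, \mathbb P(R_t \ge N/2) \ge \sum_{l \le t} l \nu_l$. For $2N^2 \le n$ it follows that
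\[
\sum_{t=1}^n \frac{\mathbb P(R_t \ge N/2)}{t^2} \ge \frac14 \sum_{l \le N^2} \nu_l \ge \frac{\nu}{8}.
\]
Multiply by $N^2$ and sum over the large powers of two $N$ with $2N^2 \le n$. The left side is at most a constant times the sum in (\ref{e:disp}). By (\ref{e:main}) the right side is of order $\log^2 n$. This proves (\ref{e:disp}).

\section{Discussion}

We expressed the transmission probability of the mirror model of density $8/9$ as a linear combination of the elementary symmetric polynomials in the squared zeros of the function $Q$. From this we proved that the conductivity grows as $(2\pi)^{-1}\log N$. We expect these zeros to be Bethe roots of an open version of the superspin chain of \cite{MarNieRie}, but the proof does not use such an interpretation.

The same growth is predicted for all $0<p<1$. Our argument needs the Yang--Baxter equation and says nothing about the other densities. The sigma model also predicts a correction of order $\log\log N$ \cite{NahSerSomOrt}. To obtain it from (\ref{e:bax}), one would have to sharpen the estimates of Section 5.

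For a ray in the plane, the expected order of the mean square displacement is $t \log t$ \cite{CohWan}. We have proved the corresponding lower bound only for the maximal displacement and in logarithmic average over time. Our upper bound is larger by one logarithm.

\end{document}
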